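# Galois representations for automorphic forms on $E_7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach an $\ell$-adic Galois representation, valued in the similitude group of $E_7$, to every automorphic representation of a definite adjoint group of type $E_7$ over a totally real field. No hypothesis is made on the weight, the ramification or $\ell$. Under a Steinberg hypothesis we also treat the other forms of $E_7$, and for generic weights we prove the Ramanujan conjecture at almost all places. The main step is the Eichler–Shimura relation for the 27-dimensional exceptional Shimura varieties.

## 1. Introduction

Let $F$ be a totally real field with absolute Galois group $\Gamma_F$, and let $G$ be an adjoint group of type $E_7$ over $F$. Fix a prime $\ell$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Embed the dual group $\hat G$ in $\mathrm{GL}_{56}$ by its minuscule representation, whose set of weights we call $\Omega$. Put $\tilde G=\mathbb G_m\cdot\hat G\subset \mathrm{GL}_{56}$. If $\pi_v$ is unramified with Satake parameter $s_v(\pi)$, put
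$$c_v(\pi)=q_v^{27/2}s_v(\pi)\in\tilde G .$$
We write $\mathrm{Frob}_v$ for geometric Frobenius.

**Theorem A.** *Assume that $G(F\otimes\mathbb R)$ is compact, and let $K^\ell\subset G(\mathbb A_{F,f}^{\ell})$ be a compact open subgroup. There is a finite set $\Sigma$ of places with the following property. For every automorphic representation $\pi$ with $\pi^{K^\ell}\ne0$, there is a continuous semisimple representation*
$$\rho_\pi:\Gamma_F\to\tilde G(\overline{\mathbb Q}_\ell),$$
*unramified outside $\Sigma$, such that $\rho_\pi(\mathrm{Frob}_v)_{\rm ss}$ is $\tilde G$-conjugate to $c_v(\pi)$ for every $v\notin\Sigma$.*

The group $\tilde G$ is the identity component of the C-group of $G$. Up to a Tate twist, Theorem A is therefore the existence statement, with compatibility at almost all places, in the conjectures of Gross [Gr] and Buzzard–Gee [BG] for these groups.

A *weight* $\xi=(\xi_\sigma)$ is a dominant weight for each real place $\sigma$. We call $\xi_\sigma$ *regular* if it lies on no wall. Let $\delta$ be half the sum of the positive roots. A discrete series representation *has weight $\xi$* if its infinitesimal character is $\xi+\delta$. This includes the irreducible representations of compact groups.

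**Theorem B.** *Let $G$ be any adjoint form of $E_7$ over $F$. Let $\pi$ be cuspidal, with $\pi_\infty$ a discrete series of weight $\xi$. Assume that $\xi_\sigma$ is regular whenever $G(F_\sigma)$ is noncompact, and that $\pi_w$ is the Steinberg representation for some finite place $w$.*

1. *There is a representation $\rho_\pi$ as in Theorem A, for some finite set $\Sigma$.*
2. *Suppose that, at some real place $\tau$, the weight $\xi_\tau$ is regular and the 56 numbers $\frac{27}2+\langle\xi_\tau+\delta,\omega\rangle$, $\omega\in\Omega$, are distinct. Then $\pi_v$ is tempered for almost all $v$. Moreover, $\rho_\pi$ is de Rham above $\ell$, and these numbers are its $\tau$-labelled Hodge–Tate weights.*

Call $G$ *Hermitian at $\tau$* if it has real form $E_{7(-25)}$ at $\tau$ and is compact at the other real places. It then has Shimura varieties $S_K$ of dimension $d=27$ over $F$, with local systems $\mathcal L_\xi$. Let $H_v(X)=\det(X-c_v)$ be the Hecke polynomial. Its coefficients lie in the spherical Hecke algebra over $\mathbb Z[1/q_v]$.

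**Theorem C.** *Let $G$ be Hermitian at $\tau$, and let $K=K^\ell K_\ell$ be neat with $K_\ell$ torsion-free. There is a finite set $\Sigma$ such that the following holds for all $v\notin\Sigma$ and all levels $K'=K^\ell K'_\ell\subset K$. The groups $H^i(S_{K',\bar F},\mathbb Z/\ell^m)$ and $H^i(S_{K',\bar F},\mathcal L_\xi)$ are unramified at $v$. The operator $H_v(\mathrm{Frob}_v)$ is zero on the former and nilpotent on the latter.*

### Previous results

For classical groups, Galois representations are obtained by transfer to $\mathrm{GL}_n$. Kret and Shin [KS] treat $\mathrm{GSp}_{2n}$ and $\mathrm{GSO}_{2n}$ under a Steinberg hypothesis, by counting points on Shimura varieties of abelian type. Certain forms on $G_2$ can be reached by theta lifting [GS, KS]. For $E_7$, to my knowledge, Galois representations were available only for explicit lifts from smaller groups, such as those of [KY].

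The congruence relation was conjectured by Blasius and Rogawski. Wu [Wu] proved it for Shimura varieties of Hodge type (see also [Lee]), and Daniels, van Hoften, Kim and Zhang [DHKZ] treat abelian type. The varieties in Theorem C are not of abelian type. Their integral models were studied in [BST] and [MY]. The latter paper announces work of Lee and Madapusi on Igusa stacks and point counts for these models, which we do not use.

### Method

Like Wu, we control the degeneration of Hecke correspondences at $p$ through an integral period map to local shtukas, and pass between the two fibres by local constancy. His proof also needs a space of $p$-isogenies of abelian varieties. We instead use a dimension estimate read off from the period map. This reduces Theorem C to a calculation at generic points, in the spirit of Faltings–Chai, Bültel and Wedhorn.

As in Taylor's work on $\mathrm{GSp}_4$ [Ta2], we then combine the congruence relation with Hodge–Tate weights instead of counting points. This gives $\rho_\pi$ for a positive proportion of all $\pi$. We show that these forms are dense in the big Hecke algebra. The use of congruences with highly ramified forms at $\ell$ is inspired by [FS] and [EP].

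The sets $\Sigma$ are not explicit, and Theorem A makes no claim at places in $\Sigma$. Our inputs on integral models, listed in §3, come from the preprints [MY], [BST] and [GM].

## 2. The 56 weights

Let $\hat T\subset\tilde T\subset\mathbb G_m^\Omega$ be the diagonal tori of $\hat G$ and $\tilde G$. The Weyl group $W$ contains $-1$ and is the full isometry group of the weight lattice. We normalize roots to have square length 2. Then $(\omega,\omega)=3/2$ for $\omega\in\Omega$, and $(\omega,\omega')=\pm1/2$ for $\omega'\neq\pm\omega$.

A *four-term relation* is an equality $\omega_1+\omega_2=\omega_3+\omega_4$.

**Lemma 2.1.** *(a) A permutation of $\Omega$ that preserves four-term relations lies in $W$.*

*(b) An affine map sending $\Omega$ into $\Omega$ is constant or lies in $W$.*

*Proof.* (a) A nonzero difference of two weights has square length 2, 4 or 6. It can be written as such a difference in 12, 2 or 1 ways respectively. The permutation preserves these numbers, so it is an isometry.

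(b) Write the map as $x\mapsto Lx+c$. Comparing the images of $\omega$ and $-\omega$ gives $(L\omega,c)=0$ and $|L\omega|^2=3/2-|c|^2$. The 28 tensors $\omega\otimes\omega$ have Gram matrix $2I+\frac14J$, where $J$ is the all-ones matrix. So they form a basis of $\mathrm{Sym}^2\mathbb R^7$, and hence $L^{t}L$ is scalar. Either $L=0$, or $L$ is invertible. In the second case $c=0$ and $L$ is an isometry. ∎

Fix a basis of the lattice of affine relations, that is, of the $(n_\omega)\in\mathbb Z^\Omega$ with $\sum n_\omega=0$ and $\sum n_\omega\omega=0$. Fix a finite $W$-stable set $\Xi$ of nonzero characters of $\hat T$ containing:

- all $56\omega$, and all $m(\omega-\omega')$ with $\omega\ne\omega'$ and $1\le m\le56$;
- all nonzero sums $\sum n_\omega\phi(\omega)$, where $(n_\omega)$ is in the basis and $\phi:\Omega\to\Omega$ is any map.

Call $s\in\hat T$ *generic* if $\chi(s)\neq1$ for all $\chi\in\Xi$.

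## 3. The congruence relation

Let $G$ and $K$ be as in Theorem C. Put $\mathbf G=\mathrm{Res}_{F/\mathbb Q}G$ and $S=S_K$, and let $\mu$ be the Hodge cocharacter. Since $-1\in W$, the cocharacters $\mu$ and $-\mu$ are conjugate, and spherical Hecke correspondences equal their transposes.

### 3.1. Inputs

Spread out $S$ together with a smooth compactification with normal crossings boundary. We consider places $v\mid p$ such that $p\nmid2\ell$, the prime $p$ is unramified in $F$, and $K_p$ is hyperspecial. Then $G_{F_v}$ is split. Let $k=\mathbb F_q$ be the residue field. For almost all $v$, the smooth model $\mathcal S/\mathcal O_v$ has ample canonical bundle and the following properties [MY, §§1.1, 1.2, 1.4].

* **(M1)** Its completion has a formally étale map to the stack $\mathrm{BT}_\infty$ of $(\mathbf G,\mu)$-apertures, whose étale realization is the canonical $K_p$-torsor. The maps to the truncations $\mathrm{BT}_n$ are smooth.
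* **(M2)** For $L/F_v$ finite, a point of $S(L)$ extends to $\mathcal O_L$ if and only if its $p$-adic Galois representation is crystalline.
* **(M3)** The covers $S_{K'}\to S$ extend to finite étale covers of $\mathcal S$.
* **(M4)** The closed points of a dense open subset of $\mathcal S_k$ lift to special points defined over unramified extensions of $F_v$. (See also [BST].)

The covers in (M3) inherit these properties. So the arguments below apply to every $K'$, with the same excluded places.

We also use the following facts about apertures [GM, Dr, MY]. An aperture in characteristic $p$ gives an $F$-crystal with $\mathbf G$-structure and a $\mathbf G$-zip. At the reduction of an $\mathcal O_L$-point, the isocrystal is $D_{\rm cris}$ of the étale realization. By Kodaira–Spencer, the canonical bundle of $\mathcal S_k$ is pulled back from the stack of zips.

For $\kappa$ algebraically closed, put $\breve K=\mathbf G(W(\kappa))$ and $H=\breve K\cap\mu(p)^{-1}\breve K\mu(p)$. The subgroup $H$ has codimension $d$. Apertures over $\kappa$ are local shtukas: they are classified by the $\breve K$-$\sigma$-conjugacy classes of elements $b=g\,\sigma(\mu(p))$ with $g\in\breve K$. Up to perfection, $\mathrm{BT}_{n,\kappa}$ is the quotient of $\mathbf G(W_n)$ by a finite-dimensional quotient of $H$, which acts on $g$ by $\sigma$-conjugating $b$.

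### 3.2. A dimension estimate

For $b\in B(\mathbf G_{\mathbb Q_p},\mu)$, let $S^b\subset\mathcal S_{\bar k}$ be the Newton stratum and $\nu_b$ the Newton point. In this subsection $\delta$ refers to $\mathbf G$. By [Zh, Theorem 3.1], the affine Deligne–Lusztig variety $X_\mu(b)$ has dimension
$$e_b=\langle\delta,\mu-\nu_b\rangle-\tfrac12\mathrm{def}(b).$$
The next lemma adapts Oort's theory of central leaves so that no isogenies are needed.

**Lemma 3.1.** *We have $\dim S^b\le\langle2\delta,\nu_b\rangle+e_b$. Every complete subvariety of $S^b$ has dimension at most $e_b$.*

*Proof.* Let $Y\subset S^b$ be closed and irreducible, and let $\kappa$ be an algebraic closure of its function field. The shtuka over $\kappa$ comes from a point of $X_\mu(b)(\kappa)$. It therefore descends to a shtuka $P_0$ over an algebraically closed subfield $\kappa_0$ of transcendence degree at most $e_b$. Let $Y'\subset Y_{\kappa_0}$ be the closure of the resulting $\kappa$-point. Then
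$$\dim Y'\ge\dim Y-e_b .$$

*The shtuka is isomorphic to $P_0$ at every geometric point of $Y'$.* Any other point is reached from the generic point by a $\kappa_0$-morphism $\operatorname{Spec}\kappa_1[[t]]\to Y'$ with $\kappa_1$ algebraically closed. Put $R=\kappa_1[[t]]^{\rm perf}$ and $\kappa_2=\overline{\kappa_1((t))}$, and fix a faithful representation of $\mathbf G$. The Newton polygon is constant, so the isocrystal is constant over $R$ [Ka, §2.7]. Morphisms of constant isocrystals over $\kappa_2$ are defined over $\kappa_1$. Hence the generic isomorphism with $P_0$, and its inverse, are defined over
$$W(R)[1/p]\cap W(\kappa_2)=W(R).$$
They preserve the tensors defining $\mathbf G$, and we can specialize them at $t=0$.

In particular, $Y'$ lies in one zip stratum. The automorphism group of a zip has unipotent reduced identity component [PWZ, Theorem 8.1], so its characters have finite order. The ample canonical bundle of $\mathcal S_k$ is therefore torsion on $Y'$. If $Y$ is complete, this forces $\dim Y'=0$, which proves the second assertion.

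It remains to show that $\dim Y'\le\langle2\delta,\nu_b\rangle$. Represent $P_0$ by $b_0=g_0\sigma(\mu(p))$, and let $\Phi=\mathrm{Ad}(b_0)\sigma$ act on $\operatorname{Lie}\mathbf G\otimes W(\kappa_0)[1/p]$. Choose a lattice $\Lambda$ that is a direct sum of isoclinic lattices, each stable under $\Phi$ or $\Phi^{-1}$. The length of $(\Lambda+\Phi\Lambda)/\Lambda$ is minus the sum of the negative slopes, which is $\langle2\delta,\nu_b\rangle$.

After scaling $\Lambda$, the sets $K_1=\exp\Lambda\subset H$ and $K_2=\exp(\Lambda+\Phi\Lambda)\subset\breve K$ are groups. For $h\in K_1$ we have $hb_0\sigma(h)^{-1}\in K_2b_0$. So, for large $n$, the $H$-orbit of $g_0$ in $\mathbf G(W_n)$ has codimension at least
$$\dim(\breve K/K_2)-\dim(H/K_1)=d-\langle2\delta,\nu_b\rangle .$$
By the smoothness in (M1), the codimension of $Y'$ in $\mathcal S_{\kappa_0}$ satisfies the same bound. ∎

**Lemma 3.2.** *Let $Z\subset\mathcal S\times\mathcal S$ be the closure of the image of a Hecke correspondence at $v$. Both projections $Z\to\mathcal S$ are proper. Under the first projection, every component of $Z_k$ dominates a component of $\mathcal S_k$.*

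*Proof.* Points related by the correspondence have conjugate $\mathbf G(\mathbb Q_p)$-valued Galois representations. Suppose that the closure of $Z$ in $\mathcal S\times\overline{\mathcal S}$ met the boundary. Lifting a closed point of the intersection to characteristic zero would give two related points, only one of which is integral. This contradicts (M2), and properness follows.

By lifting closed points in the same way, we see that the two projections of a point of $Z_k$ lie in the same Newton stratum.

Let $Y$ be a component of $Z_{\bar k}$, so that $\dim Y=d$. Let $b$ be the Newton class at the generic point of $p_1(Y)$. The fibres of $Y$ over $S^b$ are complete subvarieties of $S^b$. Lemma 3.1 gives
$$d\le\langle2\delta,\nu_b\rangle+2e_b=d-\mathrm{def}(b).$$
So $\mathrm{def}(b)=0$. By Shapiro's lemma we may view $b$ in $B(G_{F_v},\mu)$. Since $G_{F_v}$ is split, a class of defect zero is represented by $\mu'(p)$ for a dominant cocharacter $\mu'\le\mu$. As $\mu$ is minuscule, $\mu'=\mu$. Thus $b$ is the ordinary class, $e_b=0$, and $\dim p_1(Y)=d$. ∎

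The same formulas show that every non-ordinary stratum has dimension less than $d$.

### 3.3. The generic points

View $\mu$ as a cocharacter of a split torus of $G$ over $\mathcal O_v$, and put $z=\mu(p)$. Let $M$ be its centralizer. Let $U$ be the abelian unipotent group on whose Lie algebra $z$ acts by $p^{-1}$.

Let $\tilde S\to S$ be the $K_v$-torsor of infinite level at $v$. It carries a right action of $G(F_v)$. If $y$ is a point of $\tilde S$ over an algebraically closed valued field with integral image in $S$, let $r_y(g)$ be the reduction of the image of $yg$. This is defined for all $g\in G(F_v)/K_v$, by Lemma 3.2. Write $\mathrm{Fr}$ for the $q$-Frobenius of $\mathcal S_k$.

Let $\eta$ be a generic point of $\mathcal S_k$. Let $R$ be the strict henselization of $\mathcal O_{\mathcal S,\eta}$, with fraction field $L$, and let $x\in\mathcal S(R)$ be the tautological point.

**Lemma 3.3.** *There is $y\in\tilde S(\bar L)$ above $x$ such that, for all $g\in G(F_v)$ and $n\in U(F_v)$,*
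$$r_y(zg)=\mathrm{Fr}\,r_y(g),\qquad r_y(ng)=r_y(g).\tag{1}$$

*Proof.* **Step 1: the first identity at special points.** Take an unramified special point with ordinary reduction, as in (M4), and a point $y=[h,a]$ of $\tilde S$ above it. Its Newton cocharacter is, up to sign, the average of the local Galois conjugates of $\mu_h$. Because the reduction is ordinary, the average over $\Gamma_{F_v}$ has the same length as $\mu_h$. By strict convexity, $\mu_h$ is defined over $F_v$.

Let $s:W_{F_v}\to F_v^\times$ be the reciprocity map sending arithmetic Frobenius elements to uniformizers. The reciprocity law of the canonical model gives
$$\sigma y=y\,\mu_y(s(\sigma)),\qquad \mu_y=a_v^{-1}\mu_h^{\pm1}a_v .$$

Inertia fixes the image of $y$ in $S$. So for each $c\in\mathcal O_v^\times$ there is $\gamma\in G(F)$ fixing $h$ with $\gamma^{-1}\mu_h(c)\in aKa^{-1}$. Since $\gamma$ commutes with $\mu_h(c)$, it lies in a compact subgroup of $G(\mathbb A_F)$, and so has finite order. As $K_\ell$ is torsion-free, $\gamma=1$. Thus $\mu_y(\mathcal O_v^\times)\subset K_v$.

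By the Iwasawa decomposition, $\mu_y$ is $K_v$-conjugate to $n\mu n^{-1}$ for some $n\in U(F_v)$. The commutator of $n$ and $\mu(c)$ is $(1-c^{-1})n$, in additive notation, and it lies in $U(\mathcal O_v)$. Taking $c\not\equiv1$ gives $n\in U(\mathcal O_v)$. After changing $y$ by an element of $K_v$, we have $\mu_y=\mu$. Choosing $\sigma$ with $s(\sigma)=p$ now gives the first identity for this $y$.

**Step 2: the first identity at $\eta$.** Let $B\subset G(F_v)/K_v$ be finite and contain the identity coset. Let $\mathcal Z$ be the closure of the image of
$$\tilde S\to\mathcal S^{B\cup zB},\qquad y\mapsto(yg)_g,$$
and write $t_g$ for its projections. The map $t_1$ is proper.

The equations $t_{zg}=\mathrm{Fr}\circ t_g$, for $g\in B$, define a closed subset of $\mathcal Z_k$. Its image under $t_1$ is closed. By Step 1 and (M4) the image is dense, so it contains $\eta$. Since $\mathcal Z\times_{\mathcal S}\operatorname{Spec}R$ is finite and flat over $R$, some $y$ above $x$ satisfies the first identity for all $g\in B$.

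Such $y$ form a closed subset of the compact fibre above $x$. Letting $B$ grow, we obtain one $y$ that works for all $g$.

**Step 3: the second identity.** Put
$$J=\{j\in G(F_v): r_y(jg)=r_y(g)\text{ for all }g\},\qquad J_0=J\cap K_v .$$
Then $J$ is a closed subgroup, and by Step 2 it is normalized by $z$. Its $\mathbb Q_p$-Lie algebra is therefore a sum $\mathfrak j_{-1}\oplus\mathfrak j_0\oplus\mathfrak j_1$, where $z$ acts on $\mathfrak j_i$ by $p^i$.

The group $\Gamma_L$ acts on $y$ through a homomorphism to $K_v$. It acts trivially on the residue field of $\bar L$, so the image of this homomorphism lies in $J_0$.

The image of $yz^{-m}$ in $S$ reduces to $\mathrm{Fr}^{-m}(\eta)$. This point has degree $q^{md}$ over the residue field of $R$. So the image of $yz^{-m}$ has at least $q^{md}$ conjugates over $L$. It follows that
$$q^{md}\le[J_0:J_0\cap z^{-m}J_0z^m]=O(p^{m\dim\mathfrak j_{-1}}).$$
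Hence $\mathfrak j_{-1}=\operatorname{Lie}U(F_v)$, and $J$ contains an open subgroup of $U(F_v)$. Conjugating by powers of $z$ gives $U(F_v)\subset J$. ∎

### 3.4. Proof of Theorem C

Write $H_v(X)=\sum a_iX^i$. For $a$ in the Hecke algebra, let $a^M$ be its pushforward from $G(F_v)/K_v$ to
$$U(F_v)\backslash G(F_v)/K_v=M(F_v)/M(\mathcal O_v).$$
This is the normalized Satake transform to $M$, multiplied by the $(-\frac12)$-th power of the modulus character of $MU$. That character has value $q^d$ at $z$, and $q^{d/2}\mu$ is a root of $H_v$. Therefore $\sum_i z^i\cdot a_i^M=0$. By (1),
$$\sum_i\ \sum_{g\in G(F_v)/K_v}a_i(g)\,[\mathrm{Fr}^i\,r_y(g)]=0.\tag{2}$$

Let $[a_i]_k$ be the specialization of the Hecke cycle of $a_i$. Equation (2) says that the cycle
$$\sum_i(1\times\mathrm{Fr}^i)_*[a_i]_k$$
vanishes over every generic point of the first factor. By Lemma 3.2, it is zero.

The covers in (M3) are tamely ramified along the boundary, by Abhyankar's lemma. So their cohomology is locally constant over $\operatorname{Spec}\mathcal O_v$ and commutes with base change. Cycles that are proper over both factors act on this cohomology, compatibly with specialization [SGA 4½, *Cycle*]. This proves the theorem for $\mathbb Z/\ell^m$, at every level $K'$.

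A lattice in $\mathcal L_\xi$ becomes constant modulo $\ell^m$ at some deeper level. By the Hochschild–Serre spectral sequence, $H_v(\mathrm{Frob}_v)^{i+1}$ kills $H^i$ of its reduction modulo $\ell^m$. Now let $m\to\infty$. ∎

## 4. Transfer to the Shimura variety

Given $G$ and a finite place $u$, there is a form of $G$ with any prescribed archimedean components that is isomorphic to $G$ at all finite places other than $u$ [Ko1, §§1–2].

Call $f\in C_c^\infty(G(F_u))$ *stable cuspidal* if its strongly regular orbital integrals vanish off the elliptic set and are constant on stable classes. Two such functions on inner forms are *associated* if their elliptic orbital integrals agree up to one nonzero constant.

The following is the standard simple comparison of trace formulas; compare [Ko3, §4], [Lab] and [KS].

**Proposition 4.1.** *Let $G_1,G_2$ be forms identified at all finite places other than $u$. Let $\xi$ be regular at each real place where $G_1$ or $G_2$ is noncompact. Let $\Pi_i$ be any discrete series of $G_i(F\otimes\mathbb R)$ of weight $\xi$, and let $f_1,f_2$ be associated stable cuspidal functions at $u$. Then the two distributions*
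$$h\longmapsto\sum_{\pi\text{ cuspidal on }G_i,\ \pi_\infty=\Pi_i}m(\pi)\operatorname{tr}\pi_u(f_i)\operatorname{tr}\pi^{u,\infty}(h)\qquad(i=1,2)$$
*agree up to a nonzero constant.*

*Proof.* Let $f_{i,\infty}$ be a pseudo-coefficient of $\Pi_i$. Apply the trace formula to $f_{i,\infty}f_ih$, which is cuspidal at two places [Ar1, §7].

The infinitesimal character is regular, so the spectral side is the trace on the discrete spectrum [Ar2, §3]. By the theorems of Salamanca-Riba and Vogan–Zuckerman, the regularity of $\xi$ forces every unitary representation with this infinitesimal character to be a discrete series. By Wallach's theorem, the automorphic representations that contribute are then cuspidal. So the spectral side is the stated sum.

The geometric side has only elliptic semisimple terms. Its pre-stabilization [Ko1, §9; Lab] has the form
$$\sum_\gamma a(\gamma)\sum_{\kappa}O^\kappa_\gamma(f_{i,\infty}f_ih).$$
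Here $\gamma$ runs over the elliptic stable classes of the split form, with connected centralizer $I$. The element $\kappa$ runs over $Z(\hat I)^{\Gamma_F}/Z(\hat G)$. The coefficient $a(\gamma)$ does not depend on $i$.

The orbital integral of $f_i$ at a semisimple element vanishes unless that element is elliptic at $u$. At an elliptic element, with Euler–Poincaré measure, it is the constant term of the Shalika germ expansion along any elliptic torus of the centralizer [Ko2, §§1, 3]. Elliptic tori transfer to all inner forms. So stability and matching extend to singular classes, with the usual Kottwitz signs.

If $\gamma$ is elliptic at $u$, each global $\kappa\ne1$ remains nontrivial in the finite group $Z(\hat I)^{\Gamma_{F_u}}/Z(\hat G)$. Its local $\kappa$-orbital integral is then a constant times the sum of a nontrivial character of a finite group, which is zero. So only $\kappa=1$ contributes.

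Finally, up to a nonzero constant, the stable orbital integrals of $f_{i,\infty}$ depend only on $\xi$ [Ko3, §3]. The two geometric sides are therefore proportional. ∎

We next construct stable cuspidal idempotents at a place $u\mid\ell$. For each $w\mid\ell$, choose a small $\mathbb Z_\ell$-lattice $\Lambda_w\subset\operatorname{Lie}G(F_w)$ with $[\Lambda_w,\Lambda_w]\subset\ell^2\Lambda_w$. Put $K_w(n)=\exp(\ell^n\Lambda_w)$.

**Lemma 4.2.** *Let $G'_u$ be an inner form of $G_{F_u}$. There is an integer $c$ with the following property. For all large $n$, there is a character $\chi_n$ of $K_u(n)/K_u(n+c)$ whose extension by zero to $G(F_u)$ is stable cuspidal and has an associated function on $G'_u$.*

*Proof.* Let $T$ be an unramified maximal torus on which Frobenius acts by a Coxeter element. It is elliptic, so it occurs in both groups. The Coxeter element has characteristic polynomial $\Phi_2\Phi_{18}$, whose value at 1 is 2. Hence $\hat T^{\Gamma_{F_u}}=Z(\hat G)$. It follows that $T$ comes from no proper endoscopic group, and that its regular stable classes are single conjugacy classes.

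Fix an additive character $\psi$, let $B$ be the Killing form, and let $\Lambda_u^*$ be the dual lattice. The regular elements with centralizer of type $T$ form an open set that is stable under scaling. So this set contains a coset $X_0+\Lambda_u^*$. Let $\varphi$ be the indicator function of this coset. Choose $\varphi'$ on $\operatorname{Lie}G'_u$ with support of the same type and the same orbital integrals.

Both functions have zero constant terms along proper parabolic subgroups. Both transfer to zero on every proper elliptic endoscopic group, and they have the same transfer to the split form. The Fourier transform commutes with constant terms. By Waldspurger's theorem, completed by Ngô, it also commutes with endoscopic transfer up to nonzero constants [Wa; KV, Theorem 4.1.3]. So $\hat\varphi$ and $\hat\varphi'$ are associated stable cuspidal functions on the Lie algebras.

For large $n$, transport them to the groups by $Y\mapsto\exp(\ell^nY)$. The function $\hat\varphi$ is a multiple of $\psi(B(X_0,Y))1_{\Lambda_u}(Y)$. If $\ell^cX_0\in\Lambda_u^*$ and $n\ge c$, the latter becomes a character of $K_u(n)/K_u(n+c)$. ∎

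An *eigensystem* is a character $\lambda$ of the spherical Hecke algebra outside $\Sigma$. It has parameters $s_v(\lambda)$ and $c_v(\lambda)$.

**Lemma 4.3.** *In the setting of Theorem C, let $\xi_\tau$ be regular. Suppose that, for every discrete series $\Pi$ of weight $\xi$, the eigensystem $\lambda$ occurs in a cuspidal representation with archimedean component $\Pi$ and with nonzero $K^\ell$-fixed vectors. Then there is a semisimple representation $V$ of $\Gamma_F$, unramified outside $\Sigma$ and de Rham above $\ell$, such that:*

* **(V1)** *For $v\notin\Sigma$, every eigenvalue of $\mathrm{Frob}_v$ on $V$ is an eigenvalue of $c_v(\lambda)$.*
* **(V2)** *The set of $\tau$-labelled Hodge–Tate weights of $V$ is $\{\frac{27}2+\langle\xi_\tau+\delta,\omega\rangle:\omega\in\Omega\}$.*

*Proof.* Take $K'_\ell$ small. Let $V$ be the semisimplification of the generalized $\lambda$-eigenspace in the interior cohomology $H^{27}_!(S_{K',\bar F},\mathcal L_\xi)$. Theorem C gives (V1).

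By [DLLZ] and [LLZ], interior cohomology is de Rham. Its Hodge–Tate decomposition is given, Hecke-equivariantly, by the interior coherent cohomology of the terms of the dual BGG complex. These terms are indexed by $\Omega$, and their Hodge degrees are the numbers in (V2). For each term, some discrete series of weight $\xi$ has nonzero $\bar\partial$-cohomology in the relevant degree. Cusp forms inject into interior coherent cohomology [Ha]. So every one of these Hodge degrees occurs in $V$. ∎

## 5. Recovering the dual group

Call $\xi$ *generic at $\tau$* if $\xi_\tau$ is regular and $\xi_\tau+\delta$ pairs nontrivially with every nonzero vector of the form $\omega_1+\omega_2-\omega_3-\omega_4$.

There are finitely many Galois extensions of $F$ of degree at most $56!$ that are unramified outside $\Sigma$. Choose a finite set $Q$ of places outside $\Sigma$ such that no nontrivial one of them splits at every place of $Q$.

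**Proposition 5.1.** *Let $V$ be semisimple, unramified outside $\Sigma$, and satisfy (V1) and (V2). Assume that $\xi$ is generic at $\tau$ and that $s_v(\lambda)$ is generic for $v\in Q$. Then there is a continuous $\rho_\lambda:\Gamma_{F,\Sigma}\to\tilde G(\overline{\mathbb Q}_\ell)$ such that:*

*(a) $\rho_\lambda(\mathrm{Frob}_v)$ and $c_v(\lambda)$ have the same characteristic polynomial whenever $\mathrm{Frob}_v$ lies in a certain dense open subset of $\Gamma_{F,\Sigma}$;*

*(b) $\rho_\lambda(\mathrm{Frob}_v)_{\rm ss}$ is $\tilde G$-conjugate to $c_v(\lambda)$ whenever $v\notin\Sigma$ and $s_v(\lambda)$ is generic.*

*Proof.* Let $\mathcal M$ be the Zariski closure of the image of $\Gamma_F$ in $\mathrm{GL}(V)$. It is reductive. Let $A$ be a maximal torus, $D$ its centralizer in $\mathcal M$, and $\Omega'$ the set of weights of $A$ on $V$.

The Hodge–Tate cocharacter factors through $\mathcal M^\circ$, so it is conjugate to a cocharacter of $A$. By (V2), $|\Omega'|\ge56$.

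**Step 1: $D$ embeds in $\tilde T$.** Let $c\in D$. It is semisimple, because a power of it lies in $A$. After multiplying $c$ by an element of $A$, we may assume that it centralizes $\mathcal M^\circ$. By Chebotarev's theorem, the elements of $cA$ that are conjugate to semisimple parts of Frobenius elements are Zariski dense in $cA$. By (V1), they have at most 56 distinct eigenvalues. Hence $|\Omega'|=56$, and $c$ acts by a scalar on each weight space.

For a Frobenius element with 56 distinct eigenvalues, the inclusion in (V1) is an equality. The coset $cA$ is irreducible, and there are finitely many bijections $\Omega\to\Omega'$. So there is one bijection $\beta_c$ under which $cA\subset\mathbb G_m^{\Omega'}$ lands in $\tilde T\subset\mathbb G_m^\Omega$. Then $A$ also lands in $\tilde T$, so $\beta_c$ preserves four-term relations.

In the other direction, matching Hodge–Tate weights gives a bijection $\Omega'\to\Omega$. It preserves four-term relations because $\xi$ is generic. The two sets therefore have equally many four-term relations, and so $\beta_c^{-1}$ also preserves them.

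By Lemma 2.1(a), $\beta_1^{-1}\beta_c\in W$. Identify $\Omega'$ with $\Omega$ through $\beta_1$. Then $D\subset\tilde T$, and restriction to $A$ creates no new four-term relations.

**Step 2: $\mathcal M^\circ D$ maps to $\tilde G$.** Let $\alpha$ be a root of $\mathcal M^\circ$. Its root vector maps some weight space $V_{\omega_2}$ nontrivially to some $V_{\omega_1}$. By Step 1, the character $\tilde\alpha=\omega_1-\omega_2$ of $\tilde T$ is the same for all pairs whose difference restricts to $\alpha$.

The set $\Omega$ lies on a sphere, so it contains no three-term arithmetic progression. Thus $\langle\omega,\alpha^\vee\rangle\in\{0,\pm1\}$ for all $\omega$. The reflection $s_\alpha$ therefore permutes $\Omega$ by
$$\omega\mapsto\omega-\langle\omega,\alpha^\vee\rangle\tilde\alpha .$$
By Lemma 2.1(a) this permutation lies in $W$, and the formula shows that it is a reflection. So $\tilde\alpha$ is a root of $\tilde G$, with coroot $\alpha^\vee$.

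The roots $\tilde\alpha$ are stable under their own reflections. As $E_7$ is simply laced, they form a closed subsystem. Their root groups, together with $A$, generate a reductive subgroup of $\tilde G$ with the same root datum as $\mathcal M^\circ$. This gives an embedding $j:\mathcal M^\circ\to\tilde G$ that is the identity on $A$.

In both groups, $D$ acts on the $\alpha$-root space through $\tilde\alpha$. Since $D\cap\mathcal M^\circ=A$, the map $j$ extends to $\mathcal M^\circ D$ by the inclusion $D\subset\tilde T$. Every semisimple element of $\mathcal M^\circ D$ is conjugate into $D$. So $g$ and $j(g)$ always have the same set of eigenvalues.

**Step 3: $\mathcal M=\mathcal M^\circ D$.** Let $N\subset\mathcal M$ be the stabilizer of a Borel pair $(B,A)$. Then $\mathcal M=\mathcal M^\circ N$, and $D$ is the kernel of the action of $N$ on $\Omega'$. So $\mathcal M/\mathcal M^\circ D=N/D$ has order at most $56!$.

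If this quotient is nontrivial, some $\mathrm{Frob}_v$ with $v\in Q$ has nontrivial image in it. By Steinberg's theorem a semisimple automorphism stabilizes a Borel pair, so the semisimple part of $\mathrm{Frob}_v$ is conjugate into $N\smallsetminus D$. It then permutes $m$ weight spaces cyclically, for some $2\le m\le56$. Hence two of its eigenvalues differ by a nontrivial $m$-th root of unity. By (V1), this contradicts the genericity of $s_v(\lambda)$.

**Step 4: Frobenius elements.** Let $\rho_\lambda$ be the composite of $\Gamma_F\to\mathcal M$ with $j$. The elements with 56 distinct eigenvalues form a dense open subset of each component of $\mathcal M$. Their preimage in $\Gamma_{F,\Sigma}$ is open and dense, and (V1) gives (a) there. By continuity, $\det\rho_\lambda(\mathrm{Frob}_v)=q_v^{756}$ for *all* $v\notin\Sigma$.

Now let $s=s_v(\lambda)$ be generic, and conjugate $\rho_\lambda(\mathrm{Frob}_v)_{\rm ss}$ to an element $t\in\tilde T$. By (V1), there is a map $\phi:\Omega\to\Omega$ with
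$$\omega(t)=q_v^{27/2}\,\phi(\omega)(s)\qquad(\omega\in\Omega).$$
Since $s$ is generic, $\phi$ preserves all affine relations. If $\phi$ had constant value $\omega_0$, the determinant would give $\omega_0(s)^{56}=1$, which is excluded. So $\phi\in W$ by Lemma 2.1(b). This proves (b). ∎

## 6. Density

Let $G$ and $K^\ell$ be as in Theorem A. Shrinking $K^\ell$, we may assume that it is a product of local subgroups. Fix a real place $\tau$ and a place $u\mid\ell$. Let $G'$ be a form that is Hermitian at $\tau$ and equal to $G$ at all finite places other than $u$.

Let $\Sigma$ be given by Theorem C for $G'$, the level $K^\ell$ and some small level at $\ell$. Choose $Q$ as in §5, and fix a weight $\xi$ that is generic at $\tau$.

Put $K_\ell(n)=\prod_{w\mid\ell}K_w(n)$ and $K_\ell=K_\ell(0)$. The space
$$Y=G(F)\backslash G(\mathbb A_{F,f})/K^\ell$$
is a finite union of free $K_\ell$-orbits. Indeed, the stabilizers are finite and $K_\ell$ is torsion-free.

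Let $\mathbb T$ be the closure of the spherical Hecke algebra outside $\Sigma$ in $\prod_n\operatorname{End}C(Y/K_\ell(n),\mathbb Z_\ell)$. It is a compact ring, and it acts continuously and faithfully on $C(Y,\mathbb Z_\ell)$.

Automorphic forms of any weight $\xi'$ are the smooth vectors for the diagonal action of $K_\ell$ on $C(Y,V_{\xi'})$. Here $V_{\xi'}$ is the algebraic representation of highest weight $\xi'$. So the eigensystem of every $\pi$ in Theorem A extends to a continuous homomorphism $\mathbb T\to\overline{\mathbb Q}_\ell$.

Call $\lambda$ *good* if:

- it comes from some $\pi$ of weight $\xi$ with $\pi^{K^\ell}\neq0$ and $\operatorname{tr}\pi_u(\chi_n)\ne0$, for some $n$ as in Lemma 4.2; and
- $s_v(\lambda)$ is generic for all $v\in Q$.

The function $\chi_n$ is a positive multiple of an idempotent $e_n$, so its traces are nonnegative. Apply Proposition 4.1 and the linear independence of eigensystems. They show that a good $\lambda$ satisfies the hypothesis of Lemma 4.3 for $G'$. Hence **every good $\lambda$ has a representation $\rho_\lambda$ as in Proposition 5.1.**

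**Proposition 6.1.** *Let $0\neq t\in\mathbb T$, and let $Q'\supset Q$ be a finite set of places outside $\Sigma$. There is a good $\lambda$ with $\lambda(t)\ne0$ such that $s_v(\lambda)$ is generic for all $v\in Q'$.*

*Proof.* Let $M_n$ be the space of forms of weight $\xi$ and level $K^\ell K_\ell(n+c)$. Put $N_n=[K_\ell:K_\ell(n+c)]$. The ring $\mathbb T$ acts semisimply on $M_n$ and commutes with $e_n$. We compare two counts.

*First count: the rank of $t$ on $e_nM_n$ is at least $\varepsilon N_n-o(N_n)$, for a fixed $\varepsilon>0$.* Let $E$ be a finite extension of $\mathbb Q_\ell$ over which $V_\xi$ is defined. As a representation of $K_\ell$, the space $C(Y,V_\xi)$ is a finite sum of copies of $C(K_\ell,E)$. So $t$ acts by a nonzero matrix over $\mathcal O_E[[K_\ell]][1/\ell]$. Choose a nonzero entry $a$, and scale it to be integral and nonzero modulo the uniformizer.

Let $\mathbb F$ be the residue field of $E$ and let $e=\dim K_\ell$. Since $K_\ell$ is uniform, the graded ring of $\mathbb F[[K_\ell]]$ is $\mathbb F[x_1,\dots,x_e]$. The corank of $a$ on $C(K_\ell/K_\ell(m),E)$ is therefore at most
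$$\dim\mathbb F[x_1,\dots,x_e]/(\operatorname{gr}a,\ x_1^{\ell^m},\dots,x_e^{\ell^m})=O(\ell^{m(e-1)}).$$
For $m=n+c$ this is $o(N_n)$. On the other hand, the image of $e_n$ in the regular representation of $K_\ell/K_\ell(n+c)$ has dimension $\varepsilon N_n$. Here $\varepsilon=[K_u(n):K_u(n+c)]^{-1}$ does not depend on $n$. This proves the first count.

*Second count: the eigenforms in $M_n$ that are non-generic at some $v\in Q'$ span a space of dimension $o(N_n)$.* This space is the kernel of the Hecke operator $\Delta$ whose Satake transform is
$$\prod_{v\in Q'}\prod_{\chi\in\Xi}(\chi(s_v)-1).$$
For a fixed Hecke operator $f$ and large $n$, we have $\operatorname{tr}(f\mid M_n)=f(1)\dim M_n$. Indeed, only finitely many elements of $G(F)$ can contribute to the trace, and each nontrivial one is excluded once $n$ is large.

Apply this to the powers of $\Delta^*\Delta$. The normalized spectral measures of $\Delta^*\Delta$ have uniformly bounded support, so they converge weakly to the pushforward of the spherical Plancherel measure. By Macdonald's formula, the Plancherel measure is absolutely continuous on a compact torus. So its pushforward has no atom at $0$, which proves the second count.

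For large $n$ the first count exceeds the second. Some eigenform in $e_nM_n$ therefore has the required properties. ∎

## 7. Proof of Theorem A

**A 56-dimensional representation.** By Proposition 6.1 and compactness, $\mathbb T$ is a closed subring of $\prod_{\lambda\text{ good}}\overline{\mathbb Q}_\ell$, with the subspace topology. For $g\in\Gamma_{F,\Sigma}$, put
$$\theta(g)=(\operatorname{tr}\rho_\lambda(g))_\lambda .$$

Take finitely many good $\lambda$, and intersect their dense open sets from Proposition 5.1(a). At a Frobenius element in this intersection, the corresponding components of $\theta$ are those of the Hecke operator $\operatorname{tr}c_v$. Such Frobenius elements are dense. So every finite projection of $\theta(g)$ lies in the corresponding projection of $\mathbb T$. By compactness, $\theta(g)\in\mathbb T$.

Thus $\theta$ is a continuous $\mathbb T$-valued pseudocharacter of dimension 56. Let $\lambda_\pi$ be the eigensystem of $\pi$. By [Ta1, Theorem 1], $\lambda_\pi\circ\theta$ is the trace of a continuous semisimple representation
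$$r:\Gamma_{F,\Sigma}\to\mathrm{GL}_{56}(\overline{\mathbb Q}_\ell).$$

**Reduction to $\tilde G$.** The image of $r$ is a compact $\ell$-adic Lie group. Choose $g_1,\dots,g_a$ whose images generate it topologically. Given places $v_1,\dots,v_m\notin\Sigma$, put $g_{a+j}=\mathrm{Frob}_{v_j}$. Consider the morphism
$$\Psi:\tilde G^{a+m}/\!/\tilde G\longrightarrow(\mathrm{GL}_{56}^{a+m}/\!/\mathrm{GL}_{56})\times(\tilde G/\!/\tilde G)^m,$$
where the groups act by conjugation and the last factor records the last $m$ entries. It is finite by Vinberg's theorem [Vi], so its image is closed.

Take a regular function over $\mathbb Q$ that vanishes on this image. By Procesi's theorem, it is a polynomial in traces of words and in class functions on $\tilde G$. Evaluate the traces using $\theta$ on words in the $g_i^{\pm1}$. Evaluate the class functions at the $c_{v_j}$, using the Satake isomorphism. The result is an element of $\mathbb T[1/\ell]$.

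By Proposition 5.1(b), this element is killed by every good $\lambda$ that is generic at $v_1,\dots,v_m$. By Proposition 6.1, it is zero. Applying $\lambda_\pi$, we see that the point
$$\big((r(g_i))_i,\ (c_{v_j}(\pi))_j\big)$$
lies in the image of $\Psi$.

Represent a preimage by a tuple with closed $\tilde G$-orbit. By Richardson's theorem, this tuple generates a subgroup with reductive Zariski closure. It is therefore semisimple in $\mathrm{GL}_{56}$, and hence conjugate to $(r(g_i))_i$. So some conjugate of $r$ takes values in $\tilde G$ and has the required Frobenius classes at $v_1,\dots,v_m$.

By Vinberg's theorem again, the $\tilde G$-valued conjugates of $r$ fall into finitely many $\tilde G$-conjugacy classes. One of these classes therefore works for all $v\notin\Sigma$. ∎

## 8. Proof of Theorem B

Kottwitz's Euler–Poincaré functions at $w$ are stable cuspidal, and they are associated on inner forms. Their trace on an irreducible unitary representation is nonzero exactly for the trivial and the Steinberg representations [Ko2, §2].

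If $\xi$ is regular at some place, strong approximation excludes the trivial representation as a component at $w$. Then all terms in the sum of Proposition 4.1, with $u=w$, have the same sign. So $\lambda_\pi$ occurs on any form $G_2$ allowed in that proposition, with any discrete series of weight $\xi$ at infinity.

**(1)** If $G$ is definite, this is Theorem A. Otherwise, transfer $\lambda_\pi$ to a definite form and apply Theorem A.

**(2)** Transfer $\lambda_\pi$ to a form that is Hermitian at $\tau$. Let $V$ be given by Lemma 4.3, and enlarge $\Sigma$ so that it works for both $V$ and $\rho_\pi$.

We first show that $V$ is pure of weight 27 at each $v\notin\Sigma$. By local constancy in the $\ell$-adic tower, $\mathcal L_\xi$ has the same geometric monodromy on the special and generic fibres. By Borel density, it is irreducible on each component. Its determinant is trivial, so it is pure of weight 0 by Lafforgue's theorem [Laf, Proposition VII.7; De, §1]. By Weil II, the interior cohomology in degree 27 is pure of weight 27.

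Let $\mathcal M$ be the Zariski closure of the image of $\Gamma_F$ on $V\oplus\rho_\pi$. Consider the condition that every eigenvalue of an element on $V$ is also an eigenvalue of that element on $\rho_\pi$. This condition is Zariski closed. By (V1) and Chebotarev's theorem, it holds on all of $\mathcal M$.

So every weight of a maximal torus $A\subset\mathcal M$ on $V$ is a weight on $\rho_\pi$. By (V2) and our hypothesis, $V$ has at least 56 distinct weights. The two sets of weights are therefore equal.

For $v\notin\Sigma$, some power of the semisimple part of $\mathrm{Frob}_v$ is conjugate into $A$. That power has the same set of eigenvalues on $V$ and on $\rho_\pi$. By purity, all eigenvalues of $c_v(\pi)$ have absolute value $q_v^{27/2}$. Hence $s_v(\pi)$ lies in a compact subgroup, and $\pi_v$ is tempered.

Finally, the map $\mathcal M^\circ\to\mathrm{GL}(V)$ is injective on $A$, so it is injective. Over a finite extension of $F$, the representation $\rho_\pi$ thus lies in the tensor category generated by $V$. It is therefore de Rham above $\ell$. Its $\tau$-labelled Hodge–Tate weights are those in (V2), because the two sets of $A$-weights coincide. ∎
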